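\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,latexsym}

\title{Reversible Walks and the Limits of\\ Transitive Closure Logic on Trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{proposition}{Proposition}[section]
\newenvironment{pf}{\noindent\textsc{Proof}\ \ }{$\;\;\;\Box$\medskip}
\newcommand{\TC}{\mathsf{TC}}
\newcommand{\DTC}{\mathsf{DTC}}
\newcommand{\Aut}{\mathcal{A}}
\newcommand{\hole}{\square}
\newcommand{\down}{\mathsf{down}}
\newcommand{\dn}{\mathrel{\downarrow}}
\newcommand{\up}{\mathrel{\uparrow}}
\newcommand{\beh}[1]{\langle #1\rangle}

\begin{document}
\maketitle

\begin{abstract}
Tree-walking automata with pebbles, and the monadic transitive closure
logics that correspond to them, describe only some of the regular tree
languages. We prove that it is undecidable which ones. This holds for
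every class between deterministic one-pebble automata and full monadic
transitive closure logic. We also prove that pebble automata cannot be
determinized: one nondeterministic automaton without pebbles has no
deterministic equivalent with any number of them. The first result involves
interpreting terms compositionally as reversible automata. We
attach a regular language to each finite partial
multiplication table, and show that it is definable exactly when the
table embeds in a finite group.
\end{abstract}

\section{Introduction}

A tree-walking automaton is a finite automaton that moves along the
edges of its input tree. Adding nested pebbles gives a machine model for
first-order logic with monadic transitive closure, in its deterministic
and positive forms \cite{EH}. On words all these formalisms define the
regular languages. On trees even the full logic falls short of them
\cite{CS}. Two basic questions arise; see \cite{Bsurvey} for background.
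\begin{quotation}
\noindent\textbf{Definability:} Can one decide whether a given regular
tree language is recognized by a pebble automaton, or is definable with
monadic transitive closure?

\smallskip
\noindent\textbf{Determinization:} Can every pebble automaton be made
deterministic, if it is given enough extra pebbles?
\end{quotation}
We answer both in the negative.

Our constructions have parallels in Abramsky's structural account of reversible
computation \cite{Abr}. There a term is compiled, one constructor at a
time, into an automaton computing a partial injection. Components
interact by feedback, and an argument needed several times is split into
copies told apart by their addresses. Similar ideas suit a walking
automaton, which has no stack on which to save its state during a
recursive call. If the call permutes the states, the saved state is not
lost. If each call has its own copy of the argument, the address of the
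copy records where to resume.

We use both devices to evaluate terms of unbounded depth without pebbles.
For the lower bounds we go in the opposite direction, and recover
permutations from automata that were not assumed to be reversible.

\subsection*{Related Work}

Boja\'nczyk and Colcombet proved that automata without pebbles cannot be
determinized \cite{BC1} and do not recognize all regular languages
\cite{BC2}. Boja\'nczyk, Samuelides, Schwentick and Segoufin \cite{BSSS}
extended the second result to pebbles. For each $n$ they also found a
tree-walking automaton, depending on $n$, with no deterministic
$n$-pebble equivalent. This left determinization open. Ten Cate and
Segoufin \cite{CS} separated the full logic from the regular languages.
The closest undecidability result is Boja\'nczyk's \cite{Bsep}, on
\emph{separating} two regular languages by a deterministic automaton
without pebbles. To our knowledge, the following results are new.
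\begin{itemize}
\item Definability is undecidable for every class between deterministic
one-pebble automata and monadic transitive closure logic
(Theorem~\ref{undec}).
\item Separability is undecidable for nondeterministic tree-walking
automata, and for all the classes just mentioned (Theorem~\ref{sep}).
\item A single tree-walking automaton defeats all deterministic pebble
automata (Theorem~\ref{det}). Thus deterministic monadic transitive
closure is strictly weaker on trees than positive monadic transitive
closure.
\end{itemize}

Several tools are borrowed. The patterns of Section~5.1 and the analysis
of moves in Section~5.2 adapt \cite{BC2}; we prove the versions we need.
Hiding the bracketing of a derivation behind such patterns is the method
of \cite{Bsep}. Computing with conjugates of a permutation comes from
Barrington \cite{Bar}. Checking the premises of an evaluation procedure
by that same procedure recalls Potthoff \cite{Pot}, and the passage from
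separation at one level to definability at the next recalls Place and
Zeitoun \cite{PZ}. Section~7 uses the reversible traversal of
\cite{Sip,LMT}, and a Ramsey argument in the tradition of \cite{Pud}.

\section{The Computational Model}

Trees are finite terms over a finite ranked alphabet. A \emph{pattern} is
a tree some of whose leaves are holes. Its \emph{ports} are its root and
its holes. A \emph{context} is a pattern with one hole $\hole$.

A \emph{tree-walking automaton} has finitely many states, including an
initial and a final one. A transition depends on the state, and on the
label and child number of the current node (the root has child number
$0$). It changes the state, and stays put or moves to the parent or a
specified child. The automaton \emph{accepts from} a node if some run
starting there in the initial state reaches the final state. It accepts a
tree if it accepts from the root.

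A \emph{pebble automaton} also has finitely many pebbles, which it can
drop, detect and lift, in last-in first-out order. A \emph{nested
automaton} of depth $0$ is a tree-walking automaton. At depth $n+1$,
transitions may also depend on the truth or falsity of finitely many
\emph{tests}. A test says that some automaton of depth at most $n$
accepts from the current node, or that it accepts the subtree at the
current node.

The logic $\TC$ extends first-order logic on ordered trees by the
reflexive transitive closure of formulas $\psi(x,y)$. Here $x$ and $y$
are single node variables, and $\psi$ may have parameters. In the
fragment $\DTC$, closure is applied only to formulas of the form
$\psi(x,y)\wedge\forall y'(\psi(x,y')\rightarrow y'=y)$. We use two known
results.

\begin{theorem}\label{known}
(i) \cite{EH} Deterministic pebble automata recognize exactly the
$\DTC$-definable tree languages. Nondeterministic ones recognize exactly
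those definable in $\TC$ with only positive occurrences of closure.\\
(ii) \cite{CS} Nested automata recognize exactly the $\TC$-definable tree
languages.
\end{theorem}

\subsection{Behaviours}

A \emph{congruence} $\approx$ is an equivalence of finite index on trees
and on contexts, compatible with the constructors and with substitution.
Its classes are called \emph{types}. A node splits a tree as $C[t]$. We
say that $\approx$ \emph{determines} a property of nodes if the property
depends only on the types of $C$ and $t$. Let $\approx_0$ record the root
label and, for contexts, also the child number of the hole.

Suppose that $\approx$ refines $\approx_0$ and determines the tests of a
nested automaton $\Aut$. We let the final state move freely, so that an
accepting run may end where it began. An \emph{environment} for a pattern
is a context type for its root and a tree type for each hole. It fixes
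the outcomes of all tests in the pattern, and hence a directed graph on
pairs (node, state). The \emph{behaviour} of the pattern in this
environment is reachability in this graph, restricted to the ports.

Write $X\approx' Y$ if $X\approx Y$ and the two have the same behaviour
in every environment. We call $\approx'$ the \emph{refinement} of
$\approx$ by $\Aut$.

\begin{proposition}\label{tower}
Every $\TC$-definable language is a union of types of a congruence
obtained from $\approx_0$ by finitely many refinements.
\end{proposition}
\begin{pf}
The graph of a composite pattern is the union of the graphs of its parts,
in the induced environments, glued at the ports. So $\approx'$ is a
congruence. It determines both tests associated with $\Aut$. Apply
Theorem~\ref{known}(ii), and refine by each constituent automaton in
turn, innermost first.
\end{pf}

\section{Background on Partial Multiplication Tables}

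\begin{definition}
A \emph{table} is a finite set $P$ with an element $1$, an involution
$a\mapsto\bar a$, and a partial product such that
$1a=a1=a$ and $a\bar a=\bar aa=1$ for all $a$. A \emph{homomorphism} to a
group is a map preserving the products that are defined. The table is
\emph{embeddable} if it has an injective homomorphism to a finite group.
\end{definition}

If $P$ is not embeddable, then some pair $p\neq q$ is identified by every
homomorphism to a finite group. Otherwise a product of homomorphisms
would be injective. We call such a pair \emph{inseparable}.

Slobodskoi \cite{Slo} proved that no algorithm decides, given a finite
group presentation and a word, whether the word is nontrivial in some
finite quotient. The following consequence is standard, by an argument of
Evans \cite{Eva}.

\begin{proposition}\label{tables}
Embeddability of tables is undecidable.
\end{proposition}
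\begin{pf}
Given a presentation and a word $w$, let $U$ consist of the generators,
their inverses, and all prefixes of $w$ and of the relators. List the
tables $P$ of size at most $2|U|$ that admit a map $f:U\to P$ with the
following properties. It sends inverse generators to inverse elements,
the empty word and the relators to $1$, and $w$ to an element other than
$1$. Moreover $f(ua)=f(u)f(a)$ whenever $ua\in U$ and $a$ is a letter.

If a listed table is embeddable, then $w$ survives in a finite quotient.
Conversely, in such a quotient the images of $U$ and their inverses form
a listed table.
\end{pf}

\section{Compiling terms into reversible walks}

Given a table $P$, take its elements as constants. Add a binary symbol
$\cdot$, and binary symbols $c_{p,q,a}$ for $p,q,a\in P$ with $p\neq q$.
Interpret $\cdot$ as the product of $P$, and put
\[ c_{p,q,a}(p,p)=1, \qquad c_{p,q,a}(q,q)=a, \]
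leaving $c_{p,q,a}$ undefined elsewhere. A tree has a \emph{value} in $P$
if every operation in its bottom-up evaluation is defined. Let $L_P$ be
the set of trees that have a value. This is a regular language, and an
automaton for it is computable from $P$.

\begin{proposition}\label{upper}
Let $P$ be embeddable. Then a deterministic tree-walking automaton
computes the value of each tree in $L_P$, and a deterministic one-pebble
automaton recognizes $L_P$.
\end{proposition}
\begin{pf}
For $d\geq2$ and $n\geq1$, the group
$\mathbb{Z}_n^d\rtimes\mathbb{Z}_d$ has two elements of order $d$ whose
product has order $n$. Take the cyclic shift $x$, and $x^{-1}v$ with
$v=(1,-1,0,\ldots,0)$.

Embed $P$ in a finite group $G$. Choose a nonempty finite set $\Omega$ on
which $G$ acts freely, with $|\Omega|$ divisible by the orders of all the
above groups for $d,n\leq|G|$. Each of those groups also acts freely on
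$\Omega$. In a free action, an element of order $n$ has only cycles of
length $n$. Since permutations of the same cycle type are conjugate, for
every symbol $c_{p,q,a}$ there are permutations $\sigma,\tau$ of $\Omega$
with
\[ a=\sigma^{-1}(p^{-1}q)\,\sigma\;\tau^{-1}(p^{-1}q)\,\tau . \]
Compile each tree $t$ to a permutation $\pi(t)$, composing from left to
right:
\[ \begin{array}{rcl}
\pi(a)&=&a\\
\pi(s\cdot t)&=&\pi(s)\,\pi(t)\\
\pi(c_{p,q,a}(s,t))&=&
 \sigma^{-1}p^{-1}\,\pi(s)\,\sigma\tau^{-1}p^{-1}\,\pi(t)\,\tau .
\end{array} \]
By induction, if $t$ has value $a$ then $\pi(t)=a$. A depth-first walk
holding an element of $\Omega$ applies $\pi(t)$ to it, by applying a
fixed permutation at each visit to a node. As $G$ acts freely, the image
of one chosen element reveals the value.

To recognize $L_P$, visit all binary nodes. For each child of such a
node, drop the pebble on the child, perform this walk in its subtree, and
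lift the pebble. Check that the two results correspond to elements of $P$
on which the operation at the node is defined. A tree in $L_P$ passes
every check. Any other tree has a minimal subtree without a value. The
children of that subtree are evaluated correctly, so its check fails.
\end{pf}

\section{Extracting finite groups from nondeterministic walks}

Call a congruence \emph{confusing} if there are trees $t_a$, $a\in P$,
all of one type, such that $t_a$ has value $a$. In this section we fix a
confusing congruence $\approx$, such trees $t_a$, and a refinement
$\approx'$. We show that if $P$ has an inseparable pair, then $\approx'$
is confusing too.

We first pad the product so that the automaton has little use for the
bracketing. We then isolate a part of the automaton that sees only the
sequence of leaves, and find a finite group in that part.

\subsection{Padding the product}

A context $C$ is \emph{transparent} if $C[t]$ has value $a$ whenever $t$
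does, for every $a$. The $\approx'$-types of transparent contexts form a
finite monoid $S$. Choose a transparent $E$ whose type is an idempotent
in the minimal ideal of $S$. Then $ESE$ is a group. Put
\[ Y=E[t_1],\qquad X(x,y)=E[\,E[x]\cdot E[y]\,]. \]
Choose transparent contexts $G$ and $H$, beginning and ending with $E$,
whose types are inverse in $ESE$ to those of $X(\hole,Y)$ and
$X(Y,\hole)$ respectively. Define
\[ B(x,y)=X(G[x],H[y]),\qquad x_a=X(Y,E[t_a]),\qquad Z=x_1 . \]
Thus $B$ computes the product of $P$, and $x_a$ has value $a$. Since
$G[Z]\approx' Y\approx' H[Z]$, we have
\begin{equation}\label{unit}
B(\hole,Z)\;\approx'\;E\;\approx'\;B(Z,\hole).
\end{equation}

A \emph{$B$-pattern} is a pattern, other than a bare hole, built from
copies of $B$, the $x_a$ and holes. We speak likewise of $B$-trees and
$B$-contexts. We regard each $B$ as one binary node and each $x_a$ as one
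leaf. Adding $E$ at a port of a $B$-pattern does not change its
behaviour. By (\ref{unit}), neither does \emph{erasing} a leaf $Z$
together with its parent, where a remaining bare hole is read as $E$.

All the $x_a$ are $\approx$-equivalent to $Z$. Hence every $B$-tree has
the $\approx$-type of $Z$, and every $B$-context that of $E$. Call a
context type $\gamma$ of $\approx$ \emph{stable} if $\gamma E=\gamma$. If
we place a $B$-pattern under a stable $\gamma$ and give its holes the
type of $Z$, then all its pieces receive this same environment. Each
piece therefore has one fixed graph. We take the disjoint union of these
graphs over all stable $\gamma$. From now on, a \emph{state} is a pair of
such a $\gamma$ and a state of the automaton.

Let $W$ be reachability from the middle port of $EE$ to itself. Write
$\beh{C}$ for reachability between the ports of $C$ after the edges $W$
have been added at every port. Every piece has $E$ at each port, so these
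edges are already implied wherever two pieces meet. Thus $\beh{\cdot}$ is
computed compositionally, and monotonically, by gluing. For a context,
$\down(C)$ is the root-to-hole part of $\beh{C}$.

\begin{proposition}\label{basic}
(i) If $C$ is a transparent $B$-context, then $\beh{C^n}=\beh{E}$ for
some $n\geq1$, and the part of $\beh{C}$ from either port to itself is
$W$. For two such contexts, $\down(CC')=\down(C);\down(C')$.\\
(ii) If $s,s'$ are $B$-trees and $\beh{s}=\beh{s'}$, then $s\approx's'$.
\end{proposition}
\begin{pf}
(i) The type of $C$ lies in the finite group $ESE$, which gives $n$. For
$E$ itself, each same-port relation is $W$, since $EEE\approx'EE$ and
either pair of adjacent factors can be replaced by $E$. For $C$, that
relation contains $W$ and is contained in the one for $C^n$. So in
$CC'$ all excursions from the middle port are in $W$, and can be absorbed
into the adjacent steps.

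(ii) The trees $E[s]$ and $E[s']$ have the same behaviour under each
stable type. Every $\gamma E$ is stable, so
$s\approx'E[E[s]]\approx'E[E[s']]\approx's'$.
\end{pf}

\subsection{Loops}

Number the root of $B$ by $0$, and its left and right holes by $1$ and
$2$. Write $B_{ij}$ for the part of $\beh{B}$ from port $i$ to port $j$.
By (\ref{unit}), $B_{ii}=W$. A pair in $B_{ij}$ with $i\neq j$ is a
\emph{move}. For a $B$-tree $s$, a pair in $\beh{s}$ is a \emph{pass} of
$s$.

Write $\dn$ and $\up$ for the root-to-hole and hole-to-root parts of
$\beh{E}$. A \emph{down loop} is a state $\beta$ with $\beta\dn\beta$,
and an \emph{up loop} is a state $\alpha$ with $\alpha\up\alpha$. We
regard the direction as part of the loop. Both relations are finite and
idempotent, so each of their pairs factors through a loop. Consequently
every move factors through a loop at each end. Also, a pass preceded by
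$\dn$ or followed by $\up$ is still a pass. So between two moves we may
assume that a pass leads from a down loop to an up loop.

A down loop $\beta$ \emph{ignores the left} if $B_{02}(\beta,\beta)$, and
\emph{ignores the right} if $B_{01}(\beta,\beta)$. For an up loop, use
$B_{20}$ and $B_{10}$ respectively. A loop that ignores a side can travel
past anything hanging on that side. Our hypotheses are invariant under
exchanging left and right, and under reversing all edges. We use both
symmetries freely.

\begin{proposition}\label{oneside}
Every loop ignores at least one side.
\end{proposition}
\begin{pf}
Suppose that a down loop $\beta$ ignores neither. Let $C_1$ be the set of
states at the leaf of $B(Z,\hole)$ from which $\beta$ can be reached at
the hole. Define $C_2$ in the same way for $B(\hole,Z)$.

A path from $\beta$ to $\beta$ down $B(\hole,Z)$ must visit the leaf, so
$B_{02}(\beta,\sigma)$ for some $\sigma\in C_2$. Consider
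$B(\hole,B(Z,Z))$. By erasing, at each of the three ports of the inner
$B$, the states that lead to $\beta$ at the hole are exactly those of
$C_2$. From $\beta$ at its root we reach $\sigma$ at its right leaf, so
$\beta\in C_2$. From any state of $C_1$ at its left leaf we reach $\beta$
at its right leaf. Hence $C_1\subseteq C_2$.

Let $T$ be the complete $B$-tree of height three with all leaves $Z$.
Take a path from $\beta$ to $\beta$ down $B(T,\hole)$. It visits a leaf
of $T$, since otherwise $\beta$ would ignore the left. Let $y$ be the
first leaf reached. The state there belongs to $C_1$, and hence to $C_2$.

Suppose that the address of $y$ in $T$ contains two left turns. Replace
the right siblings at these turns by holes, and fill the old hole with
$Z$. The path to $y$ remains valid: its excursions into those siblings
reached no leaf, and so belong to $W$. From $y$ it can continue to
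$\beta$ at the lower hole, by the definition of $C_1$. Erasing all leaves
$Z$ gives $B_{01}(\beta,\beta)$, a contradiction. Otherwise the address
contains two right turns, and $C_2$ gives $B_{02}(\beta,\beta)$ in the
same way.
\end{pf}

A loop is \emph{blind} if it ignores both sides. It is \emph{rightward}
if it is a down loop that does not ignore the left, or an up loop that
does not ignore the right. \emph{Leftward} is the mirror notion. By
Proposition~\ref{oneside}, each loop is of exactly one of these three
kinds.

\begin{proposition}\label{step}
Let $t$ be a $B$-tree of value $1$, and $\beta$ a down loop that ignores
the right. Suppose that
$(\beta,\sigma)\in\down(B(t,\hole))\setminus B_{02}$. Then there is a
rightward up loop $\alpha$ with $(\beta,\alpha)\in\beh{t}\setminus W$ and
$B_{12}(\alpha,\sigma)$.
\end{proposition}
\begin{pf}
The path consists of a move to $t$, a pass ending in an up loop $\alpha$,
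and a move $B_{12}(\alpha,\sigma)$. Perform the first move and the pass
in $B(t,Z)$, and then use $\alpha\up\alpha$. This gives
$(\beta,\alpha)\in\beh{t}$. If $(\beta,\alpha)$ were in $W$, then
$B_{01}(\beta,\beta)$ would give $B_{02}(\beta,\sigma)$. If $\alpha$
ignored the right, then $(\beta,\alpha)$ would lead from root to root in
the transparent context $B(t,\hole)$, and so would be in $W$.
\end{pf}

\subsection{Walking along the leaves}

A \emph{right traveller} is a pair $(\alpha,\beta)\in B_{12}$, where
$\alpha$ is an up loop ignoring the left and $\beta$ is a down loop
ignoring the right, of one of two kinds:
\begin{description}
\item[Sweep] $(\beta,\alpha)$ is a pass of $Z$.
\item[Jump] Both $\alpha$ and $\beta$ are blind.
\end{description}
Left travellers are the mirror images. A traveller gives a path from any
leaf to the neighbouring leaf in its direction, whatever the bracketing.
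A jump gives a path to any leaf in its direction.

By Proposition~\ref{step} with $t=Z$, and by symmetry, every rightward
loop is a component of a right sweep. Moreover, if
$B_{12}(\alpha,\beta)$, then
\begin{equation}\label{link}
\begin{array}{l}
\alpha\up\alpha' \ \mbox{ for every right sweep } (\alpha',\beta),\\
\beta'\dn\beta \ \mbox{ for every right sweep } (\alpha,\beta').
\end{array}
\end{equation}
For the first line, in $B(\hole,Z)$ move to $Z$, pass it, and go up. The
second line is symmetric. So a move from left to right with a rightward
end can be replaced by a sweep, after extending the adjacent passes.

Given a word $u=a_1\cdots a_n$ over $P$, put the leaves
$x_{a_1},\ldots,x_{a_n}$ in a row. A \emph{run} on $u$ proceeds as
follows. A traveller $(\alpha,\beta)$ arriving at a leaf $x$ is replaced
by a traveller $(\alpha',\beta')$ with $(\beta,\alpha')\in\beh{x}$, which
sets off in its own direction. A jump may instead continue unchanged.

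Let $h(u)$ relate each traveller entering the row to those that can then
leave it. Right travellers enter on the left and leave on the right, and
left travellers do the opposite. We obtain $h(uv)$ from $h(u)$ and $h(v)$
by feedback across their common boundary, the operation used for linear
application in \cite{Abr}. So $h$ is a homomorphism to a finite monoid
$M$, whose product is monotone for inclusion. Its unit $\mathsf{id}$ is
the identity relation. Call $u$ \emph{passable} if
$h(u)\supseteq\mathsf{id}$.

\begin{proposition}\label{realize}
Let $D$ be a $B$-context whose hole is rightmost, and whose leaves spell
a passable word. Then $\beh{E}\subseteq\beh{D}$.
\end{proposition}
\begin{pf}
It suffices to take each loop through $D$. This is immediate for a loop
that ignores the left. Any other down loop $\beta$ is rightward, and lies
in a right sweep. Descend in state $\beta$ to the first leaf, and follow
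a run carrying that sweep across the row. Its last step reaches the hole
in state $\beta$. Up loops follow by reversing edges.
\end{pf}

To find passable words, we must turn paths in trees into runs.

\begin{proposition}\label{split}
Let $x=x_a$, $y=x_{\bar a}$ and $t=B(x,y)$. Let $\beta$ be a rightward
down loop and $\alpha$ a rightward up loop, with
$(\beta,\alpha)\in\beh{t}\setminus W$. Then for some $k\geq1$ there is a
run on $(a\bar a)^k$ that begins with a pass from $\beta$ at the first
leaf, and ends with a pass to $\alpha$ at the last.
\end{proposition}
\begin{pf}
Choose a path for $(\beta,\alpha)$ in $B(x,y)$ with the fewest passes of
leaves. It consists of a move from the root, passes separated by moves
between $x$ and $y$, and a move to the root. We simulate each move.
Throughout, we use the fact that a root-to-root path in a transparent
$B$-context lies in $W$.

\smallskip\noindent
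\emph{Case 1: the first and last moves.} Let the first move end in
$\beta'$. If it goes to $x$, then $\beta\dn\beta'$, and the next pass
absorbs it. Suppose that it goes to $y$. If $\beta'$ ignored the left, we
could make this move at the root of $B(\hole,t)$, descend to $y$, finish
the path in $t$, and ascend in state $\alpha$. This would put
$(\beta,\alpha)$ in $W$. So $\beta'$ lies in a right sweep
$(\alpha',\beta')$. Making the move in $B(x,Z)$ shows that
$(\beta,\alpha')\in\beh{x}$. We pass $x$ in this way and sweep to $y$.
The last move is symmetric.

\smallskip\noindent
\emph{Case 2: a move $(\alpha',\beta')$ from $x$ to $y$.} If either loop
is rightward, use (\ref{link}). Otherwise $\alpha'$ ignores the right and
$\beta'$ ignores the left. In $B(t,B(\hole,t))$, descend to the first $t$
and follow the path as far as $\alpha'$. Ascend, make the move at the
outer node, and descend to $y$ in the second $t$. Finish the path there
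and ascend. Again $(\beta,\alpha)\in W$, so this cannot happen.

\smallskip\noindent
\emph{Case 3: a move $(\alpha',\beta')$ from $y$ to $x$.} If either loop
is leftward, use the mirror image of (\ref{link}). If both are blind, the
move is a jump. Three possibilities remain.

Suppose that $\alpha'$ is blind and $\beta'$ is rightward. Follow the
path as far as $\alpha'$ inside $B(t,\hole)$, and ascend. This shows that
$(\beta,\alpha')\in W$. Now in $B(Z,\hole)$ go down to the hole in state
$\beta$, change to $\alpha'$, move to $\beta'$ at $Z$, and sweep back to
$\beta'$ at the hole. Thus $\beta\dn\beta'$. Since $\beta$ ignores the
right, $B_{01}(\beta,\beta')$ holds. This shortens the chosen path, a
contradiction.

The possibility that $\alpha'$ is rightward and $\beta'$ is blind is
excluded in the same way, after applying both symmetries.

Finally, suppose that both are rightward. Take a right sweep
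$(\alpha',\beta'')$. In $B(B(Z,Z),\hole)$, go down in state $\beta''$ to
the second $Z$, and pass it to $\alpha'$. Move to $\beta'$ at the first
$Z$, and sweep on to $\beta'$ at the hole. Thus $\beta''\dn\beta'$. So we
can sweep from $y$ to the \emph{next} copy of $x$ in the row, and resume
the simulation there.
\end{pf}

\begin{proposition}\label{cancel}
For each $a\in P$, some word $(a\bar a)^K$ with $K\geq1$ is passable.
\end{proposition}
\begin{pf}
It suffices to carry each traveller across some positive power of
$a\bar a$, and take a common multiple. Jumps cross every word. By
symmetry we need only consider a right sweep $(\alpha,\beta)$. If $\beta$
ignores the left, then $B(\hole,Z)$ shows that $(\beta,\alpha)\in W$, and
the sweep crosses every leaf. So let $\beta$ be rightward.

Put $t=B(x_a,x_{\bar a})$ and $R=\down(B(t,\hole))$. By
Proposition~\ref{basic}, $R^n$ is $\dn$ for some $n$. Hence there is a
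closed $R$-walk of down loops
$\beta=\beta_0,\beta_1,\ldots,\beta_n=\beta$.

We claim that no pair $(\beta_i,\beta_j)$ lies in $B_{02}$. Such a pair
would lie in both $R$ and $R^n$. The period of the strongly connected
component of $\beta$ would then divide both $n-1$ and $n$. So any two of
its states would be joined by a walk of length a positive multiple of
$n$, and hence related by $\dn$. From $\beta\dn\beta_i$ and
$\beta_j\dn\beta$ we would get $B_{02}(\beta,\beta)$, a contradiction.

In particular, each $\beta_i$ is rightward. Proposition~\ref{step} gives
rightward up loops $\alpha_i$ with
$(\beta_i,\alpha_i)\in\beh{t}\setminus W$ and
$B_{12}(\alpha_i,\beta_{i+1})$. Proposition~\ref{split} turns these
passes into runs, and (\ref{link}) joins the runs by sweeps. By the first
line of (\ref{link}), the last sweep can be $(\alpha,\beta)$.
\end{pf}

\subsection{The finite group}

\begin{proposition}\label{confuse}
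If $P$ has an inseparable pair $p,q$, then $\approx'$ is confusing.
\end{proposition}
\begin{pf}
Let $V$ be the set of words spelled by $B$-trees of value $1$. It is
closed under $u\mapsto au\bar a$. It is also closed under inserting one
member anywhere into another, since a subtree of value $1$ can be
attached next to any leaf. By monotonicity, the passable members of $V$
are closed under insertion too.

Choose a passable $z\in V$ with $e=h(z)$ maximal. For any passable
$u\in V$, the relation $h(uz)$ contains both $h(u)$ and $e$, so it equals
$e$. Hence $h(u)\subseteq e$ and $ee=e$. Put $\varphi(a)=e\,h(a)\,e$.
Insert $z$ between and around all letters of a passable word
$(a\bar a)^K$. The result is a passable member of $V$ whose image
contains $e$. Therefore
\[ (\varphi(a)\varphi(\bar a))^K=e . \]
So the $\varphi(a)$ are units of the finite monoid $eMe$, and generate a
finite group $\Gamma$. Extend $\varphi$ multiplicatively to words.

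The set $N=\varphi(V)$ is a subgroup of $\Gamma$. It is normal, since $V$
contains $a\bar a$ and $au\bar a$ for $u\in V$. If $ab=c$ in $P$, then
$ab\bar c$ and $c\bar c$ belong to $V$. Thus $a\mapsto\varphi(a)N$ is a
homomorphism from $P$ to $\Gamma/N$, and it identifies $p$ with $q$. It
follows that $\varphi(qu\bar p)=e$ for some $u\in V$.

Inserting $z$ between and around the letters of $qu\bar p$ gives a word
with image $e$, which is therefore passable. It is spelled by a context
\[ D=B(s_1,B(s_2,B(s_3,\hole))) \]
in which $s_1,s_2,s_3$ have values $q,1,\bar p$. So $D$ takes value $p$
to value $q$, and $\beh{E}\subseteq\beh{D}$ by
Proposition~\ref{realize}. Likewise, some $D'$ with
$\beh{E}\subseteq\beh{D'}$ takes value $q$ to value $p$. The chain
\[ \beh{x_p}\subseteq\beh{D[x_p]}\subseteq\beh{D'[D[x_p]]}
   \subseteq\cdots \]
has two equal consecutive terms. By Proposition~\ref{basic}(ii), we
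obtain trees $s_p\approx's_q$ of values $p$ and $q$.

Finally, let $t'_a$ be the product of the trees $c_{p,q,b}(s,s)$ over all
$b\in P$, in a fixed order and bracketing, where $s=s_q$ if $b=a$ and
$s=s_p$ otherwise. Then $t'_a$ has value $a$, and all the $t'_a$ are
$\approx'$-equivalent.
\end{pf}

\section{Undecidability}

The trees $a\cdot1$ show that $\approx_0$ is confusing. So if $P$ is not
embeddable, every congruence in Proposition~\ref{tower} is confusing, by
Proposition~\ref{confuse}.

\begin{theorem}\label{char}
For a table $P$, the following are equivalent:
(i) $P$ is embeddable;
(ii) a deterministic one-pebble automaton recognizes $L_P$;
(iii) $L_P$ is $\TC$-definable.
\end{theorem}
\begin{pf}
Proposition~\ref{upper} and Theorem~\ref{known} give (i) $\Rightarrow$
(ii) $\Rightarrow$ (iii). Suppose that (iii) holds and (i) fails. Then
$L_P$ is a union of types of a confusing congruence. For $p\neq q$, the
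trees $c_{p,q,1}(t_p,t_p)$ and $c_{p,q,1}(t_p,t_q)$ have the same type.
Only the first is in $L_P$, a contradiction.
\end{pf}

With Proposition~\ref{tables}, this answers our first question. A regular
language is given by a bottom-up tree automaton, whose alphabet is part
of the input.

\begin{theorem}\label{undec}
Let $\mathcal{C}$ be a class of $\TC$-definable languages containing all
languages of deterministic one-pebble automata. It is undecidable whether
a given regular tree language belongs to $\mathcal{C}$.
\end{theorem}

This covers $\DTC$ and $\TC$. It also covers deterministic and
nondeterministic pebble automata, with any fixed positive number of
pebbles or with no bound on their number.

\begin{theorem}\label{sep}
Let $\mathcal{C}$ be a class of $\TC$-definable languages containing all
languages of deterministic tree-walking automata. Given two regular tree
languages, it is undecidable whether some member of $\mathcal{C}$
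contains the first and is disjoint from the second.
\end{theorem}
\begin{pf}
If $P$ is embeddable, Proposition~\ref{upper} separates the trees of
value $p$ from those of value $q$, for all $p\neq q$. If it is not, the
congruences of Proposition~\ref{tower} are confusing, and no such
separation exists. Apply Proposition~\ref{tables}.
\end{pf}

\section{Copying and Nondeterminism}

We now use the second device, copying. It resembles the duplication
combinator of \cite{Abr}, which tags the copies of an argument, so that each answer returns to the place
that asked for it. We put such copies into the input tree.

\subsection{Circuits}

Take constants $0,1$, a unary symbol $g$, a binary symbol $b$, and a
symbol $m$ of arity six. We define \emph{circuits} and their values by
induction.
\begin{itemize}
\item The constants $0$ and $1$ are circuits, with these values.
\item A \emph{slot} is a tree $m(s_1,\ldots,s_6)$ whose children are
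circuits of a common value. It is \emph{on} if this value is $1$, and
\emph{off} otherwise.
\item Let $T$ be built from slots using $b$, with exactly three of these
slots on, say $x,y,z$ from left to right. Then $g(T)$ is a circuit. Its
value is $1$ if the three branch as $((xy)z)$, and $0$ if they branch as
$(x(yz))$.
\end{itemize}
The distinction between these two shapes, and the procedure for a single
gate below, come from \cite{BC1}.

\begin{proposition}\label{verify}
There is a tree-walking automaton that accepts a circuit if and only if
its value is $1$.
\end{proposition}
\begin{pf}
We describe a procedure that starts at the root of a circuit with a claim
$\varepsilon\in\{0,1\}$. It can finish, at the same node and with the
same claim, exactly when the claim is true. At a constant it inspects the
label.

At $g(T)$ with claim $1$, traverse $T$ from left to right, testing each
slot, until the first slot $x$ that is on. Choose a node $v$ of $T$ at or
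above $x$. Resume the traversal as though the subtree at $v$ had been
completed, and require exactly one further slot to be on. This is
possible exactly when some subtree contains $x$ and $y$ but not $z$. For
claim $0$, use the mirror procedure.

At a slot, the procedure needs to remember only its claim and the number
$j\in\{0,1,2\}$ of slots found to be on. Index the six children by these
pairs $(\varepsilon,j)$. To test a slot, guess its value, enter child
$(\varepsilon,j)$, and verify the guess recursively. On return, the child
number restores $(\varepsilon,j)$. Finitely many states therefore suffice
at all depths. Correctness follows by induction.
\end{pf}

\subsection{Deterministic walks see only pairs}

We need a special case of the Ramsey theory of trees \cite{Mil}.

\begin{proposition}\label{ramsey}
For each $r$ there is a complete binary tree with the following property.
Whenever its pairs of leaves are coloured with $r$ colours, there are
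four leaves of shape $((ij)(kl))$ all of whose pairs have the same
colour.
\end{proposition}
\begin{pf}
A \emph{$0$-set} is a single leaf. A \emph{$(d+1)$-set} is a union of two
$d$-sets lying under different children of a node.

If the elements of an $rd$-set have $r$ colours, it contains a
monochromatic $d$-set. Indeed, it is made of $2^d$ many $(r-1)d$-sets.
Either each of them contains the first colour, or we can use induction on
$r$ in one of them.

Apply this twice to a large set. First colour each leaf of its left half
by its colours against a fixed large subset of the right half, and then
colour the leaves of that subset. This shrinks the halves so that all
pairs across them have one colour. Repeating inside the halves, we get
arbitrarily large sets in which the colour of a pair depends only on its
branching node.

Finally, a $(d_1+\cdots+d_r)$-set with coloured branching nodes contains,
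for some $i$, a $d_i$-set whose branching nodes all have colour $i$. This
follows by induction on the sum, decreasing the $d_i$ for the colour of
the top node. Take every $d_i=2$.
\end{pf}

Two trees $s,t$ are \emph{interchangeable} for a formula $\psi$ if
\[ C[s]\models\psi(\vec a)\quad\Longleftrightarrow\quad
   C[t]\models\psi(\vec a) \]
for every context $C$ and every tuple $\vec a$ of nodes of $C$ other than
the hole.

\begin{proposition}\label{swap}
For every finite set of $\DTC$ formulas, there are circuits of values $1$
and $0$ that are interchangeable for all of them.
\end{proposition}
\begin{pf}
We use induction on the nesting depth of quantifiers and closures. At
depth zero, take the two constants. Boolean combinations preserve
interchangeability. So consider finitely many formulas, each of the form
$\exists x\,\psi$ or the closure of a functional $\psi(x,y)$. Let $s,t$
be circuits of values $1,0$ that are interchangeable for all these
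$\psi$.

Each formula is expressible in monadic second-order logic, and so defines
a regular language of trees with marked parameters \cite{TW}. Hence only
finitely many triples of a formula, a context $C$ and a tuple $\vec a$
need be considered. Fix these representatives.

Take a complete binary tree of $b$-nodes, whose height will be chosen
later. For a set $I$ of its leaves, form $T_I$ by putting
$m(s,\ldots,s)$ at the leaves in $I$, putting $m(t,\ldots,t)$ at the
others, and adding $g$ on top. Fix a representative. By a \emph{vertex}
we mean a node of $C[T_I]$ outside these slots, or a node of either
version of one of them. Exchanging copies of $s$ and $t$ one at a time
shows that the truth of $\psi$ at given vertices is the same for all $I$
in which those vertices are present.

We shall colour pairs of slots, with a number of colours independent of
the height. The colouring will ensure that the formula has the same truth
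value for all three-element subsets $I$ of any four slots whose pairs
have one colour.

\smallskip\noindent
\emph{Case 1: $\exists x\,\psi$.} Record, for both slots of the pair,
which of their two versions contain a witness. Four slots whose pairs
have one colour agree on this information. Each $I$ turns three of them
on and leaves one off, and nothing else changes.

\smallskip\noindent
\emph{Case 2: the closure of $\psi$, from $u$ to $v$.} Here $u$ and $v$
are nodes of $C$. Two distinct successors of a vertex cannot be present
together. So a vertex has at most one successor, or it has two, one in
each version of some other slot.

Give each slot a new \emph{switch} vertex for every pair $(z_0,z_1)$,
where $z_0$ is a vertex of its off version, $z_1$ is a vertex of its on
version, and either may be missing. Draw an edge from each vertex to its
successor, except that a vertex whose successors lie in another slot
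points to the corresponding switch. A switch points to $z_1$ if its slot
is in $I$, and to $z_0$ otherwise. Delete the edge out of $v$. Every
vertex now has at most one outgoing edge, so the undirected component of
$v$ is a tree. The formula holds exactly when this component contains
$u$. Only the edges leaving switches depend on $I$.

We make this computation reversible. Give each potential edge two
\emph{ends}, and add a loose end at each of $u$ and $v$. Let $\rho$
permute the ends at each vertex cyclically. Let the involution $\iota_I$
exchange the two ends of each edge that is present, and fix all other
ends. The cycles of $\pi_I=\rho\circ\iota_I$ stay within components, and
the ends of a tree component form one cycle. So the formula holds exactly
when the two loose ends lie on the same cycle of $\pi_I$.

Let $H_i$ be the set of ends of the potential edges leaving the switches
of slot $i$. These sets are copies of one set, which is independent of
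the height. We have $\pi_I=\pi_\varnothing\circ\sigma_I$, where
$\sigma_I$ acts by the same permutation on each $H_i$ with $i\in I$, and
fixes everything else.

List all ends, one cycle of $\pi_\varnothing$ after another, each in its
cyclic order. Colour a pair $i<j$ by recording, for every two ends among
$H_i$, $H_j$ and the loose ends, whether they share a cycle and which is
listed first. Let $K$ consist of the loose ends and the $H_i$ with
$i\in I$. The colours of the pairs in $I$ determine the first-return
permutation of $\pi_\varnothing$ on $K$. Composing with $\sigma_I$ gives
the first-return permutation of $\pi_I$, and this determines the truth of
the formula.

\smallskip
Combine the colourings for all representatives, and choose the height by
Proposition~\ref{ramsey}. For the resulting slots $((ij)(kl))$, the
circuits $T_{\{i,j,k\}}$ and $T_{\{j,k,l\}}$ have values $1$ and $0$, and
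are interchangeable.
\end{pf}

\begin{theorem}\label{det}
There is a nondeterministic tree-walking automaton, without pebbles,
whose language is recognized by no deterministic pebble automaton.
Equivalently, its language is not $\DTC$-definable.
\end{theorem}
\begin{pf}
Take the automaton of Proposition~\ref{verify}. By
Proposition~\ref{swap}, every $\DTC$ sentence has the same truth value on
some circuit that it accepts and some circuit that it rejects. Apply
Theorem~\ref{known}(i).
\end{pf}

The pebble in Proposition~\ref{upper} is used to check that values exist,
so Theorem~\ref{undec} does not cover automata with no pebbles. Those
automata are known not to be closed under complement \cite{MO}, but our
arguments do not extend that result to pebbles. Two problems remain.
\begin{quotation}
\noindent\textbf{Open Questions}: Is it decidable whether a regular tree
language is recognized by a tree-walking automaton without pebbles? Are
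nondeterministic pebble automata closed under complement?
\end{quotation}

\end{document}
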